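# Bounded Cohomology of Topological Full Groups

Claude

*Autonomous unpublished manuscript*

## Abstract

We express the real bounded cohomology ring of the topological full group of a minimal ample groupoid with comparison in terms of the chain complex of the groupoid, normed by the invariant measures. This is a bounded counterpart of Li's theorem on the ordinary homology of these groups.

If there is exactly one invariant measure, it follows that the topological full group and the measurable full group have the same bounded cohomology.

For groupoids that have the tail equivalence relation as a direct factor, we decide when the full group is boundedly acyclic. Its bounded cohomology is a free graded-commutative algebra on that of the groupoid whenever the latter is finite-dimensional in each degree. Without finiteness this description fails, because Shannon entropy produces additional classes in degree three.

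## 1 Introduction

We begin with the results that led to this work, and then state our theorems.

### 1.1 Motivation and Origins

The bounded cohomology $H_b^*(G)$ of a group goes back to Johnson and Trauber [Joh], and it became a tool in geometry through the work of Gromov [Gro]. It vanishes in positive degrees if $G$ is amenable. For other groups it is rarely known in all degrees, since excision is not available.

#### 1.1.1 Vanishing and Non-Vanishing on Cantor Sets

A group is *boundedly acyclic* if its bounded cohomology vanishes in positive degrees. Matsumoto and Morita [MM] found the first non-amenable example. Monod [Mon1] proved that Thompson's group $F$ is boundedly acyclic. Together with [FLM], this shows that $H_b^*(T)$ is a polynomial ring on the bounded Euler class for Thompson's group $T$. The third Thompson group was treated by Andritsch.

**Theorem 1.1** ([And]). *Thompson's group $V$ and the homeomorphism group of the Cantor set are boundedly acyclic.*

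Both groups are topological full groups: they contain every homeomorphism that agrees locally with their elements. Andritsch expected a common explanation and asked the following.

**Question 1.2** ([And, Section 5]). Is a topological full group of the Cantor set boundedly acyclic as soon as it acts highly transitively on a dense subset?

Further vanishing theorems were obtained in [CFLM] and [WWZZ], by displacing or compressing supports. An invariant probability measure rules out compression. It also creates classes, since bounded cocycles can be integrated against it. This *transfer* construction is due to Gambaudo and Ghys [GG] for diffeomorphism groups, and was carried to higher degrees in [BM] and [Bra]. It gives lower bounds, and leaves open the problem of finding all classes.

#### 1.1.2 The Ordinary Homology of Full Groups

Extending the work of Szymik and Wahl [SW] on $V$, Li solved the corresponding problem for ordinary homology. The rational form of his result reads as follows.

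**Theorem 1.3** ([Li]). *Let $\mathcal G$ be a minimal ample groupoid with comparison whose unit space has no isolated points. Then the rational homology of its topological full group is, as a graded vector space, the free graded-commutative algebra on $H_{>0}(\mathcal G;\mathbb Q)$.*

### 1.2 Present Work

Let $\mathcal G$ be an ample groupoid with compact unit space $X$, for instance the groupoid $\Gamma\ltimes X$ of an action on a Cantor set. Its *topological full group* $F(\mathcal G)$ consists of the compact open bisections with source and range $X$. Each group in Question 1.2 is the full group of its groupoid of germs. We call $\mathcal G$ *admissible* if it is minimal, $X$ has no isolated points, and $\mathcal G$ has comparison (Definition 3.3).

#### 1.2.1 The General Formula

Suppose for the moment that $\mathcal G$ is Hausdorff; Section 3.1 gives the general definitions. Let $C_n(\mathcal G)$ be the group of compactly supported, locally constant, integer-valued functions on the space of composable $n$-tuples of non-units. These groups form the normalized chain complex of $\mathcal G$. We equip them with the seminorm
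$$\|f\|=\sup_\mu\int|f|\,d\mu ,$$
where $\mu$ runs over the invariant probability measures, extended to tuples by counting, and $\sup\emptyset=0$. With $Z_1$ denoting the $1$-cycles, put
$$L(\mathcal G)=\big(\cdots\to C_3(\mathcal G)\to C_2(\mathcal G)\to Z_1(\mathcal G)\big).$$

To a seminormed chain complex $L$ in degrees $\ge1$ we attach its Dold–Kan simplicial group $K(L)$. An $n$-simplex is a family $(v_S)$ indexed by the sets $S=\{s_0<\dots<s_k\}\subseteq\{0,\dots,n\}$ with $k\geq1$, such that $v_S\in L_k$ and, for $k\ge2$,
$$\partial v_S=\sum_i(-1)^iv_{S\setminus\{s_i\}}.$$
Let $\mathcal H^*(L)$ be the cohomology of those real cochains on $K(L)$ that are bounded wherever $\max_S\|v_S\|$ is bounded.

Elements $g_1,\dots,g_n\in F(\mathcal G)$ determine an $n$-chain, the indicator function of the composable tuples in $g_1\times\dots\times g_n$. Applying this to all faces defines a simplicial map $\tau$ from the nerve $BF(\mathcal G)$ to $K(L(\mathcal G))$.

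**Theorem 1.4.** *For every admissible groupoid $\mathcal G$, the map $\tau$ induces an isomorphism of graded rings*
$$\mathcal H^*(L(\mathcal G))\;\cong\;H_b^*(F(\mathcal G)).$$

If there is no invariant measure, the seminorm is zero and $F(\mathcal G)$ is boundedly acyclic (Corollary 3.10). This degenerate case contains Theorem 1.1, and we claim no novelty for it. Our interest is in the case of invariant measures.

#### 1.2.2 Groups Preserving a Measure

For an invariant measure $\mu$, the *measurable full group* $[\mathcal G,\mu]$ consists of the Borel bisections with conull source and range, modulo null sets.

**Theorem 1.5.** *Let $\mathcal G$ be admissible, Hausdorff and second countable, with a unique invariant probability measure $\mu$. Then restriction is an isomorphism*
$$H_b^*([\mathcal G,\mu])\cong H_b^*(F(\mathcal G)).$$
*This ring depends only on the measured groupoid, and is unchanged when the latter is restricted to a set of positive measure.*

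For free actions, the bounded cohomology of the countable group $F(\mathcal G)$ is thus an invariant of stable orbit equivalence.

For $n\ge2$, let $H_b^n(\mathcal G)$ be the cohomology of the complex of bounded linear functionals on $C_*(\mathcal G)\otimes\mathbb R$. If $\mathcal G$ is a group, this is its bounded cohomology. For a uniquely ergodic action it is $H_b^n(\Gamma;L^\infty(X,\mu))$.

Let $\mathcal R$ be the tail equivalence relation on $\{0,1\}^{\mathbb N}$ and $\beta$ the fair coin measure. Integrating over $\beta$ and evaluating a cocycle defines the *transfer* $H_b^n(\mathcal G)\to H_b^n(F(\mathcal G\times\mathcal R))$.

**Theorem 1.6.** *Let $\mathcal G$ be any minimal Hausdorff ample groupoid with compact unit space, and let $G=F(\mathcal G\times\mathcal R)$. Then $H_b^*(G)\cong\mathcal H^*(L(\mathcal G)\otimes\mathbb R)$, and the following hold.*

1. *The transfer is injective in all degrees $n\ge2$ and bijective in degree $2$.*
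2. *For each $n\geq2$, the group $G$ is $n$-boundedly acyclic if and only if $H_b^j(\mathcal G)=0$ for $2\le j\le n$.*
3. *If every $H_b^n(\mathcal G)$ is finite-dimensional, then $H_b^*(G)$ is the free graded-commutative algebra on $\bigoplus_{n\ge2}H_b^n(\mathcal G)$.*

Suppose that $\mathcal G$ is as in Theorem 1.5 and is measurably isomorphic to $\mathcal G\times\mathcal R$. Then (2) and (3) hold for $F(\mathcal G)$ and $[\mathcal G,\mu]$ as well.

For an explicit computation, take $\mathcal G=T$. Then $G$ is the union of the wreath products $T\wr\operatorname{Sym}(2^k)$ under the doubling maps, and
$$H_b^*(G)\cong\mathbb R[x_2,x_4,x_6,\dots],\qquad \deg x_{2i}=2i.$$

One might expect transfer classes and their products to account for everything, as in Theorem 1.3. They do not.

**Theorem 1.7.** *Let the free group $F_2$ act minimally on a Cantor set $X$, preserving a probability measure, and let $G=F((F_2\ltimes X)\times\mathcal R)$. Then $H_b^3(G)$ contains an explicit class, built from Shannon entropy, that lies outside the subalgebra generated by the transfer classes.*

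If $X$ is the profinite completion of $F_2$, this $G$ is the full group of a free minimal Cantor action of $F_2\times\bigoplus_{\mathbb N}\mathbb Z/2$. It is highly transitive on every orbit. So the answer to Question 1.2 is negative, and Theorem 1.6(2) gives the exact criterion for groupoids of this product form.

### 1.3 Organisation

Section 2 develops the functor $\mathcal H^*$. Section 3 proves a stability theorem, replaces full groups by a simplicial commutative monoid, and deduces Theorem 1.4. Section 4 contains the proofs of Theorems 1.5–1.7. Section 5 lists open questions.

### 1.4 Notations and Conventions

Groups are discrete. Homology and cohomology have trivial real coefficients unless stated otherwise. A group is *$n$-boundedly acyclic* if $H_b^j$ vanishes for $1\le j\le n$. A seminorm on an abelian group is a non-negative, symmetric, subadditive function vanishing at $0$. The proof of a claim inside a longer proof ends with $\dashv$.

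## 2 Bounded Cohomology

This section contains the tools that do not involve groupoids.

### 2.1 Basic Definitions

**Definition 2.1.** A *bornological simplicial set* is a simplicial set $Y$ in which each $Y_n$ is written as an increasing union of a sequence of subsets. A set is *bounded* if it lies in one of these subsets. Simplicial operators, and maps between such objects, are required to preserve bounded sets.

A real cochain is *locally bounded* if it is bounded on every bounded set. The cohomology ring of these cochains is denoted by $H^*_{lb}(Y)$.

If all sets are bounded we write $H_b^*(Y)$; for the nerve of a group this is the usual bounded cohomology. Seminormed groups carry their obvious bounded sets, so $\mathcal H^*(L)=H^*_{lb}(K(L))$.

Finite sums of simplicial operators preserve local boundedness. We may therefore use normalized cochains and the Eilenberg–Zilber theorem.

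We need three standard facts about a group $G$ (see [Fri], and [MM] for the last one).

* **(F1)** If $G$ acts on a non-empty set $\Omega$ with amenable stabilizers, then an orbit map induces an isomorphism $H_b^*(\Omega^{\bullet+1}/G)\cong H_b^*(G)$.
* **(F2)** For $H\le G$ we have $H_b^*(G;\ell^\infty(G/H))\cong H_b^*(H)$.
* **(F3)** We have $H_b^1(G)=0$, and the seminorm on $H_b^2(G)$ is a norm.

### 2.2 Bounded Cohomology via Powers

For a set $I$, let $Y^{(I)}$ be the simplicial set whose $n$-simplices are the bounded families $(y_i)_{i\in I}$ in $Y_n$. The next result lets us import theorems on ordinary homology. The passage from a bound on the number of terms to a bounded contraction follows Monod's support control principle [Mon2].

**Proposition 2.2.** *Let $\varphi\colon Y\to Y'$ be a map of bornological simplicial sets. If $Y^{(I)}\to Y'^{(I)}$ is a homology isomorphism for every $I$, then $\varphi^*\colon H^*_{lb}(Y')\to H^*_{lb}(Y)$ is an isomorphism.*

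*Proof.* Let $D$ be the mapping cone of the induced map of real chain complexes. It has the basis $Y'_n\sqcup Y_{n-1}$ in degree $n$. Call a family in $D_n$ *tame* if the number of terms is bounded, the coefficients come from a finite set, and the basis elements come from a bounded set.

**Claim.** *Every tame family of cycles $(z_i)_{i\in I}$ is the boundary of a tame family.*

Write $z_i=\sum_ja_{ij}\sigma_{ij}$. After splitting $I$ into finitely many parts, we may assume that the following do not depend on $i$:

* the number of terms and the coefficients $a_{ij}=a_j$;
* whether $\sigma_{ij}$ belongs to $Y$ or to $Y'$;
* the pattern of equalities among the basis elements occurring in the boundaries of the $\sigma_{ij}$.

Then $\sigma_j=(\sigma_{ij})_i$ is a simplex of $Y^{(I)}$ or $Y'^{(I)}$, and $\sum_j a_j\sigma_j$ is a cycle in the cone of $Y^{(I)}\to Y'^{(I)}$. By hypothesis it bounds a finite chain. The coordinates of that chain form the required family. $\dashv$

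We construct inductively a contraction $h$ of $D$ that preserves tameness. Suppose $h$ is defined below degree $n$. For a basis element $\sigma$ of $D_n$, the chain $\sigma-h\partial\sigma$ is a cycle. These cycles form a tame family when $\sigma$ ranges over a bounded set.

Partition the basis into a sequence of bounded sets, of which every bounded set meets only finitely many. Apply the claim to each of them, and let $h\sigma$ be the resulting filling.

Locally bounded cochains are bounded on tame families. Hence the dual of $h$ contracts the cone of $\varphi^*$ on locally bounded cochains. $\square$

### 2.3 Seminormed Complexes

Differentials and chain maps of seminormed complexes are assumed to preserve bounded sets. We single out two kinds of chain maps $\varphi\colon L\to L'$.

* The map is a *uniform equivalence* if every bounded set of cycles in its cone is the boundary of a bounded set. Equivalently, the maps $L^{(I)}\to L'^{(I)}$ on bounded families are quasi-isomorphisms.
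* The map is a *coarse equivalence* if, in each degree, preimages of bounded sets are bounded and every element of $L'_n$ lies within a fixed distance of $\varphi(L_n)$.

**Proposition 2.3.** *Uniform equivalences and coarse equivalences induce isomorphisms on $\mathcal H^*$.*

*Proof.* We have $K(L)^{(I)}=K(L^{(I)})$, and $K$ turns quasi-isomorphisms into weak equivalences. So the first statement follows from Proposition 2.2.

For the second, shift $L$ down by one degree and let $U_\bullet$ be the associated Dold–Kan simplicial group. Each $U_p$ is naturally a finite direct sum of groups $L_k$. Consider the bisimplicial group $(p,q)\mapsto B_qU_p=U_p^q$.

By Eilenberg–Zilber, the normalized complex of its diagonal is naturally chain homotopy equivalent to $L$. The maps involved are given by universal formulas, so they are uniform equivalences. A second application of Eilenberg–Zilber shows that the double complex $C_{lb}(B_qU_p)$ computes $\mathcal H^*(L)$.

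It therefore suffices to show that a coarse equivalence $\varphi\colon U\to U'$ of seminormed abelian groups induces an isomorphism $H^*_{lb}(BU')\to H^*_{lb}(BU)$. Here a cochain is a translation invariant function on $U^{q+1}$ that is bounded on tuples of bounded diameter.

Choose a map of sets $\psi\colon U'\to U$ such that $\varphi\psi-\mathrm{id}$ is bounded, and an invariant mean $m$ on $U'$. Define a cochain map by
$$(Tf)(y_0,\dots,y_q)=m_t\,f\big(\psi(y_0+t),\dots,\psi(y_q+t)\big).$$
The values $T\varphi^*f(y)$ and $f(y)$ are means over $t$ of $f$ on the tuples $(\varphi\psi(y_i+t))_i$ and $(y_i+t)_i$, respectively. Likewise, $\varphi^*Tf(x)$ and $f(x)$ are means of $f$ on $(\psi(\varphi x_i+t))_i$ and $(x_i+\psi t)_i$.

In both cases the corresponding entries $a_i,b_i$ of the two tuples are at uniformly bounded distance. Take the prism
$$\sum_j(-1)^jf(a_0,\dots,a_j,b_j,\dots,b_q),$$
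average it over $t$, and then average over translations of the argument with an invariant mean. This gives locally bounded homotopies from $T\varphi^*$ and $\varphi^*T$ to the identity maps. $\square$

### 2.4 Complexes of Vector Spaces

Let $L$ be a complex of seminormed real vector spaces, and let $L^*$ be its continuous dual. A functional $\lambda\in L_n^*$ gives the cochain $(v_S)\mapsto\lambda(v_{\{0,\dots,n\}})$. This defines maps $\iota\colon H^n(L^*)\to\mathcal H^n(L)$ for $n\ge1$.

**Proposition 2.4.**

1. *The map $\iota$ is injective.*
2. *If $H^j(L^*)=0$ for $j<n$ and $H^n(L^*)$ is Hausdorff, then $\iota$ is bijective in degrees $1,\dots,n$.*
3. *If all $H^j(L^*)$ are finite-dimensional, then $\mathcal H^*(L)$ is the free graded-commutative algebra on the image of $\iota$.*

*Proof.* Passing to the Hausdorff completion is a coarse equivalence and does not change $L^*$. So we assume that $L$ consists of Banach spaces. By the open mapping theorem, quasi-isomorphisms of Banach complexes are uniform equivalences.

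Let $b$ be a normalized locally bounded $m$-cochain, $m\ge1$, whose coboundary is given by some $\lambda\in L_{m+1}^*$. For an $m$-cycle $z$, let $\theta(z)$ be the value of $b$ on the simplex with top entry $z$ and all other entries zero.

An element $w\in L_{m+1}$ and $m$-cycles $z_0,\dots,z_{m+1}$ with $\partial w=\sum(-1)^iz_i$ form an $(m+1)$-simplex. Therefore
$$\lambda(w)=\sum_i(-1)^i\theta(z_i).$$
Taking $w=0$ and $(z_i)=(x,x+y,y,0,\dots)$ shows that $\theta$ is additive. Being bounded on bounded sets, it is a continuous linear functional on the cycles. Taking $z_0=\partial w$ and the other $z_i$ zero gives $\lambda=\theta\circ\partial$.

(1) Extending $\theta$ by Hahn–Banach shows that $\lambda$ is a coboundary in $L^*$. This proves injectivity in degrees $\geq2$. In degree $1$ there are no non-zero coboundaries, as $K(L)$ has a single vertex.

(2) By Hahn–Banach and the closed range theorem, $L$ is exact in degrees below $n$. So $L$ is uniformly equivalent to its subcomplex $\cdots\to L_{n+1}\to Z_n$. The Dold–Kan group of this subcomplex is trivial below dimension $n$, and its $n$-simplices are the elements of $Z_n$.

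Thus there is no cohomology in degrees $1,\dots,n-1$. By the computation above with $\lambda=0$, each normalized $n$-cocycle is a continuous linear functional on $Z_n$ that vanishes on boundaries. It extends to a cocycle in $L_n^*$.

(3) The differentials of $L^*$, hence those of $L$, have closed range. So $H_j(L)$ is finite-dimensional with dual $H^j(L^*)$. Choosing representing cycles gives a uniform equivalence $H_*(L)\to L$.

Choose a lattice $\Lambda_j$ in each $H_j(L)$. The inclusion $\Lambda_*\to H_*(L)$ is a coarse equivalence. Bounded sets in $K(\Lambda_*)$ are finite, so $\mathcal H^*(\Lambda_*)$ is the ordinary real cohomology of $\prod_jK(\Lambda_j,j)$. This is freely generated by the linear classes. $\square$

## 3 Topological Full Groups

We now prove Theorem 1.4. We first allow full groups to act on several copies of $X$, and show that this does not change their bounded cohomology.

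### 3.1 Introduction to Ample Groupoids

Throughout, $\mathcal G$ is a topological groupoid whose range and source maps $r,s$ are local homeomorphisms. Its unit space $X$ is non-empty, compact, Hausdorff and totally disconnected. The groupoid itself need not be Hausdorff or second countable.

The spaces $\mathcal G^{(n)}$ of composable tuples form the nerve of $\mathcal G$. All its simplicial operators are local homeomorphisms.

**Definition 3.1.** A *sheet space* over $\mathcal G^{(n)}$ is a compact Hausdorff space $E$ with a local homeomorphism $e\colon E\to\mathcal G^{(n)}$. Its *counting function* is $[E](z)=\#e^{-1}(z)$.

**Lemma 3.2.** *Sheet spaces with the same counting function are homeomorphic over $\mathcal G^{(n)}$.*

*Proof.* Let $[E]=[E']$. Partition $E$ into clopen sets $E_1,\dots,E_k$ on which $e$ is injective. The map $e|_{E_1}$ lifts to $E'$ near every point. Since $E_1$ is compact and totally disconnected, it lifts globally.

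The lift is injective and open, with compact image. Remove $E_1$ and this image, and use induction on $k$. $\square$

The counting functions form a commutative monoid $P_n$. Let $A_n$ be the group of functions it generates. Summation over fibres makes $P$ a simplicial commutative monoid with degreewise group completion $A$. We write $\mathbf 1$ for the constant function $1$ on $X$ and for its degeneracies.

Let $M$ be the compact, possibly empty, set of invariant Radon probability measures on $X$. For $k\in P_n$ and $\mu\in M$, let $\mu(k)$ be the integral of any vertex of $k$. By invariance, the choice of vertex does not matter. Put
$$|k|=\sup_{\mu\in M}\mu(k),\qquad \|f\|=\inf\{|k+k'|:f=k-k',\ k,k'\in P_n\}\quad(f\in A_n).$$
We apply $\mu(\cdot)$ and $|\cdot|$ to sheet spaces through their counting functions.

Let $C_*(\mathcal G)$ be the quotient of $A$ by the degenerate chains, with the quotient seminorm. For Hausdorff $\mathcal G$ this is the complex of Section 1.2.1, since the positive and negative parts of $f$ then belong to $P_n$.

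**Definition 3.3.** Let $U,U'$ be sheet spaces over $X$. An *embedding* $U\to U'$ is a pair $(\phi,\gamma)$ of continuous maps $\phi\colon U\to U'$ and $\gamma\colon U\to\mathcal G$ such that $\phi$ is injective, $s\gamma=e$ and $r\gamma=e'\phi$.

Embeddings are composed by multiplying the arrows. Bijective embeddings are called *isomorphisms*, written $U\cong U'$. The automorphisms of $U$ form a group $F(U)$, and $F(X)=F(\mathcal G)$.

The groupoid has *comparison* if $U$ embeds in $U'$ whenever $U'\neq\emptyset$ and $\mu(U)<\mu(U')$ for all $\mu\in M$.

This is the stable form of dynamical comparison; see [ABBL] for its relation to the version for subsets of $X$.

The image of an embedding is clopen and has the same measures as the domain. We write $mU$ for the disjoint union of $m$ copies of $U$. By Lemma 3.2, the counting functions of $U$ and $U'$ are joined by an edge of $P$ if and only if $U\cong U'$.

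### 3.2 Properties of Admissible Groupoids

For the rest of Section 3, let $\mathcal G$ be admissible. Sheet spaces are over $X$ unless stated otherwise.

By minimality, non-empty sheet spaces have positive measure for every $\mu\in M$. All orbits are infinite, so for each $N$ every point has a clopen neighbourhood with $N$ disjoint translates. Consequently, every sheet space can be partitioned into clopen sets $W$ with $|W|$ as small as we wish.

**Lemma 3.4.** *Let $Z$ and $W$ be sheet spaces. Let $D_1,\dots,D_m\subseteq Z$ be non-empty clopen sets with $\mu(D_i)>m\,\mu(W)$ for all $i$ and all $\mu\in M$. Then there are embeddings $W\to D_i$ with pairwise disjoint images whose union contains none of the $D_i$.*

*Proof.* Pick points $x_i\in D_i$. We choose the embeddings one after another, so that they avoid all these points.

At step $i$, the unused part $D$ of $D_i$ contains $x_i$ and satisfies $\mu(D)>\mu(W)$ for all $\mu$. By compactness of $M$, this holds with a uniform margin. Remove from $D$ a clopen neighbourhood of $\{x_1,\dots,x_m\}$ so small that the inequality persists and the remainder is non-empty. Now apply comparison. $\square$

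Given non-empty sheet spaces $Z$ and $W$, let $\Sigma_p$ be the set of tuples $w=(w_1,\dots,w_p)$ of embeddings $W\to Z$ that have pairwise disjoint images and non-empty complement $D(w)$. The set $\Sigma_0$ consists of the empty tuple. The alternating sum of deletions makes $\mathbb R[\Sigma_\bullet]$ a chain complex.

**Lemma 3.5.** *For every $N$ there is $\varepsilon>0$ with the following property. If $\mu(W)\le\varepsilon\mu(Z)$ for all $\mu\in M$, then:*

1. *for $p\le N$, the set $\Sigma_p$ is non-empty and $F(Z)$ acts transitively on it;*
2. *the complex $\mathbb R[\Sigma_\bullet]$ has an $\ell^1$-bounded contraction in degrees $p\le N$.*

*Proof.* For $w\in\Sigma_p$ we have $\mu(D(w))\ge(1-p\varepsilon)\mu(Z)$. We apply Lemma 3.4 only to such complements, with $m$ bounded in terms of $N$. Its hypothesis therefore holds for small $\varepsilon$.

(1) Non-emptiness follows from Lemma 3.4. Given $w,w'\in\Sigma_p$, the same lemma gives $p$-tuples $u$ in $D(w)$ and $u'$ in $D(w')$ that are disjoint from each other. Two disjoint tuples of embeddings are exchanged by an involution in $F(Z)$. So we can move $w$ to $u$, then to $u'$, and then to $w'$.

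(2) Let $z\in\mathbb Z[\Sigma_p]$ be a cycle of norm at most $R$. The tuples occurring in $z$ have at most $2^pR$ subtuples $t$ in total, counting the empty one. If $\varepsilon$ is small in terms of $p$ and $R$, Lemma 3.4 gives pairwise disjoint embeddings $u_t\colon W\to D(t)$ whose union contains no $D(t)$. Define recursively
$$k(t)=u_t*\big(t-k(\partial t)\big),$$
where $u_t*$ inserts $u_t$ in front.

Each term has the form $(u_{t_j},\dots,u_{t_0},t_0)$ for a chain of subtuples $t_0\subsetneq\dots\subsetneq t_j=t$. It belongs to $\Sigma_\bullet$, because $D(t_i)\subseteq D(t_0)$ and the $u_{t_i}$ do not cover $D(t_0)$.

Induction gives $\partial k(t)=t-k(\partial t)$. Hence $z=\partial k(z)$, and $k(z)$ is an integral chain whose norm is bounded in terms of $p$ and $R$.

Now define the contraction $h$ inductively, by letting $h(w)$ be such a filling of $w-h\partial w$. In each degree the norm of this cycle has a universal bound. So only finitely many conditions on $\varepsilon$ arise. $\square$

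**Corollary 3.6.** *If $b\in A_0$ is a boundary, then $b=\partial t$ for some $t\in A_1$ with $\|t\|\le\|b\|+2$.*

*Proof.* Write $b=[U]-[U']$ with $|U\sqcup U'|\le\|b\|+1$. Also write $b=\partial(k-k')$ with $k,k'\in P_1$. Then
$$[U]+r_*k+s_*k'=[U']+s_*k+r_*k'.$$
The two vertices of an edge represent isomorphic sheet spaces. Hence $U\sqcup X\sqcup Z\cong U'\sqcup X\sqcup Z$ for some sheet space $Z$.

Partition $Z$ into small pieces. By Lemma 3.5(1) with $p=1$, any two embeddings of a small piece with non-empty complements have isomorphic complements. We may thus cancel the pieces one at a time, and obtain $U\sqcup X\cong U'\sqcup X$. The arrows of this isomorphism form the required chain $t$. $\square$

### 3.3 Bounded Cohomology of Subgroups of $F(Z)$

The next proof follows Quillen's stability argument, which was adapted to bounded cohomology in [DH]. Complexes of embeddings like $\Sigma_\bullet$ are used for ordinary homology in [SW], [Li] and [KLMMS]. They take the place of the fat points in [MN] and [And].

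**Proposition 3.7.** *For every non-empty clopen subset $Y$ of a sheet space $Z$, restriction $H_b^*(F(Z))\to H_b^*(F(Y))$ is an isomorphism.*

*Proof.* We show by induction on $q$ that there is $\varepsilon_q>0$ such that the statement holds in degree $q$ whenever $Z=Y\sqcup W$ and $\mu(W)\le\varepsilon_q\mu(Y)$ for all $\mu\in M$. The general case follows by adding $Z\setminus Y$ in small pieces.

The case $q=0$ is clear. For the inductive step put $N=q+3$, and take $\varepsilon_q$ small enough for Lemma 3.5. Choose $(w_1,\dots,w_N)\in\Sigma_N$ with $w_1$ the inclusion of $W$. Put $Z_p=D(w_1,\dots,w_p)$, so that $Z_0=Z$ and $Z_1=Y$. The stabilizer of $(w_1,\dots,w_p)$ is $F(Z_p)$.

Consider the double complex $C_b^j(F(Z);\ell^\infty(\Sigma_p))$ of inhomogeneous bounded cochains. By Lemma 3.5(2), it is exact in the $p$-direction for $p\le N$. So its total cohomology vanishes in degrees $\le N$. By Lemma 3.5(1) and (F2), the other spectral sequence has
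$$E_1^{p,j}=H_b^j(F(Z_p))\qquad(p\le N).$$

Each face of $(w_1,\dots,w_{p+1})$ is obtained from $(w_1,\dots,w_p)$ by an element that permutes the $p+1$ copies of $W$. This element centralizes $F(Z_{p+1})$. All faces therefore induce the restriction map. Hence $d_1$ is restriction for even $p$ and zero for odd $p$.

If $\varepsilon_q$ is small enough, the inductive hypothesis applies to each inclusion $Z_{p+1}\subseteq Z_p$ in degrees $j<q$. Thus $E_2^{p,j}=0$ for $j<q$ and $p<N$.

It follows that $E_2^{0,q}$ and $E_2^{1,q}$ survive to the limit, so they vanish. They are the kernel and the cokernel of $H_b^q(F(Z))\to H_b^q(F(Y))$. $\square$

### 3.4 A Commutative Model

For a non-empty sheet space $U$, let $P^U$ be the connected component of $[U]$ in $P$. Given $g_i=(\phi_i,\gamma_i)\in F(U)$, let $\tau_U(g_1,\dots,g_n)$ be the counting function of
$$U\to\mathcal G^{(n)},\qquad u\mapsto\big(\gamma_1(\phi_2\cdots\phi_nu),\dots,\gamma_{n-1}(\phi_nu),\gamma_n(u)\big).$$
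This defines a simplicial map $\tau_U\colon BF(U)\to P^U$. The idea of resolving a full group along the nerve of its groupoid comes from [Li].

**Proposition 3.8.** *The map $\tau_U$ induces an isomorphism $H_b^*(P^U)\cong H_b^*(F(U))$.*

*Proof.* Let $\Omega$ be the set of continuous maps $y\colon U\to\mathcal G$ with $sy=e$. The group $F(U)$ acts on the right by
$$(y\cdot(\phi,\gamma))(u)=y(\phi u)\gamma(u).$$
Send $(y_0,\dots,y_n)\in\Omega^{n+1}$ to the counting function of
$$u\mapsto\big(y_0(u)y_1(u)^{-1},\dots,y_{n-1}(u)y_n(u)^{-1}\big).$$
For $n=0$, use the map $ry_0$.

**Claim.** *This induces a simplicial isomorphism $\Omega^{\bullet+1}/F(U)\to P^U$.*

The map is simplicial and invariant. A simplex of $P^U$ is represented by a sheet space over $\mathcal G^{(n)}$ whose last vertex is isomorphic to $U$. The arrows of such an isomorphism give $y_n$, and the arrows of the simplex then determine the other $y_i$. This proves surjectivity.

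Suppose $(y_i)$ and $(y_i')$ have the same image. By Lemma 3.2, there is a homeomorphism $\phi$ of $U$ such that the first tuple at $u$ and the second at $\phi u$ give the same point of $\mathcal G^{(n)}$. Then $\gamma(u)=y_i'(\phi u)^{-1}y_i(u)$ does not depend on $i$, and $y_i=y_i'\cdot(\phi,\gamma)$. $\dashv$

If $(\phi,\gamma)$ fixes $y$, then $\gamma$ is determined by $\phi$, and $\phi$ preserves the fibres of $ry\colon U\to X$. The latter map is a finite covering of a clopen set. Finitely many such homeomorphisms $\phi$ act as constant permutations of the sheets over a suitable clopen partition, so they generate a finite group.

All stabilizers are thus locally finite, hence amenable. Apply (F1) to the orbit of the section $y=e$ by units. The corresponding orbit map is $\tau_U$. $\square$

### 3.5 Bounded Cohomology of $F(\mathcal G)$

The last ingredient is Quillen's group completion theorem [Qui]: if $Q$ is a simplicial commutative monoid with degreewise group completion $Q^+$, then
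$$H_*(Q)[\pi_0(Q)^{-1}]\longrightarrow H_*(Q^+)$$
is an isomorphism.

**Theorem 3.9** (Theorem 1.4). *The map $\tau$ induces a ring isomorphism $\mathcal H^*(L(\mathcal G))\cong H_b^*(F(\mathcal G))$.*

*Proof.* Let $A^\circ$ be the component of $0$ in $A$. Let $A'\subseteq A^\circ$ be the subgroup of simplices all of whose vertices are $0$. Both carry the bounded sets given by the seminorm.

The normalized complex of $A'$ is $L(\mathcal G)$. The Dold–Kan isomorphism $A'\cong K(L(\mathcal G))$ and its inverse are given by universal formulas, so they preserve bounded sets. Under this isomorphism, $\tau$ corresponds to $\tau_X-\mathbf 1$.

The simplicial sets $Y^m=P^{mX}-m\mathbf 1\subseteq A^\circ$ increase with $m$. Let $Y$ be their union, and call a subset bounded if it lies in some $Y^m$. We obtain a commutative square
$$\begin{array}{ccc}BF(\mathcal G)&\longrightarrow&Y\\ \downarrow&&\downarrow\\ A'&\longrightarrow&A^\circ .\end{array}$$
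We show that the top, right and bottom maps induce isomorphisms on $H^*_{lb}$.

*The top map.* Extending automorphisms of $mX$ by the identity to $(m+1)X$ adds $\mathbf 1$ to $\tau_{mX}$. By Propositions 3.7 and 3.8, each restriction $C_b^*(Y^{m+1})\to C_b^*(Y^m)$ is therefore a quasi-isomorphism. These restrictions are also surjective.

Hence the inverse limit $C^*_{lb}(Y)$ maps quasi-isomorphically to $C_b^*(Y^1)$. By Proposition 3.8, the latter computes $H_b^*(F(\mathcal G))$.

*The right map.* Fix a set $I$, and let $Q$ be the simplicial monoid of families $(k_i)_{i\in I}$ in $P$ with $\sup_i|k_i|<\infty$. By the definition of the seminorm, $Q^+=A^{(I)}$.

Two vertices in the same component of $P$ are joined by a single edge, and $|\cdot|$ is constant on components. So the component of $m\mathbf 1$ in $Q$ is $(P^{mX})^I$.

Given a vertex $(k_i)$ of $Q$, choose $m>\sup_i|k_i|$. By comparison, the corresponding sheet spaces embed in $mX$. Adding their complements gives a vertex in the component of $m\mathbf 1$. Thus inverting $\pi_0(Q)$ is the same as inverting $\mathbf 1$.

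The group completion theorem now identifies
$$H_*(Y^{(I)})=\varinjlim_m H_*\big((P^{mX})^I\big)$$
with the homology of the component of $0$ in $A^{(I)}$. By Corollary 3.6, that component is $(A^\circ)^{(I)}$. Proposition 2.2 applies.

*The bottom map.* The simplicial group $(A^\circ)^{(I)}$ is connected, and $(A')^{(I)}$ is its subgroup of simplices with all vertices $0$. Their normalized complexes have the same homology, so the inclusion is a weak equivalence. Proposition 2.2 applies again.

It follows that the left map induces an isomorphism. Being simplicial, it respects cup products. $\square$

**Corollary 3.10.** *If an admissible groupoid has no invariant probability measure, then its full group is boundedly acyclic.*

*Proof.* The seminorm vanishes, so $L(\mathcal G)\to0$ is a coarse equivalence. $\square$

## 4 Groups Preserving a Measure

In this section all groupoids are Hausdorff. Each result is obtained by simplifying the complex $L(\mathcal G)$ with the tools of Section 2.

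### 4.1 Measurable Full Groups

*Proof of Theorem 1.5.* The Borel bisections of $\mathcal G$ modulo null sets form a Boolean inverse monoid with meets. By non-commutative Stone duality [Law], they are the compact open bisections of a Hausdorff ample groupoid $\mathcal G_\mu$. Its unit space is the Stone space of the measure algebra, and $F(\mathcal G_\mu)=[\mathcal G,\mu]$.

The measure $\mu$ is atomless and ergodic. So any two Borel subsets of $mX$ of equal measure are related by a Borel bisection, up to null sets. Consequently $\mathcal G_\mu$ is admissible, and $\mu$ is its only invariant probability measure.

The group $A_n(\mathcal G_\mu)$ is generated by the indicator functions of the sets of composable tuples in products of $n$ bisections. Intersections and differences of such sets are computed in the inverse monoid. Replacing each by the corresponding Borel subset of $\mathcal G^{(n)}$ therefore gives isometric simplicial inclusions
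$$A_n(\mathcal G)\subseteq A_n(\mathcal G_\mu)\subseteq L^1(\mathcal G^{(n)},\mu;\mathbb Z).$$
The first group is dense in the last. Hence $L(\mathcal G)\to L(\mathcal G_\mu)$ is isometric, with dense image in degrees $\ge2$.

For degree $1$, let $z$ be a cycle of $\mathcal G_\mu$, and choose $f\in A_1(\mathcal G)$ with $\|f-z\|\le1$. Then $\|\partial f\|\le2$. By Corollary 3.6, $\partial f=\partial t$ for some $t\in A_1(\mathcal G)$ with $\|t\|\le4$. The cycle $f-t$ lies within distance $5$ of $z$.

Thus $L(\mathcal G)\to L(\mathcal G_\mu)$ is a coarse equivalence. It is compatible with $\tau$, so Theorem 1.4 and Proposition 2.3 give the isomorphism. The last assertion is Proposition 3.7 for $\mathcal G_\mu$. $\square$

The same Stone construction shows that Theorem 1.4 applies to the full group of every ergodic, countable, measure-preserving equivalence relation on a standard atomless probability space.

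### 4.2 Products with the Tail Equivalence Relation

Let $\mathcal G$ be minimal. We now allow $X$ to be finite.

**Lemma 4.1.** *The groupoid $\mathcal G\times\mathcal R$ is admissible. Its invariant probability measures are the products $\mu\times\beta$ with $\mu\in M$.*

*Proof.* Minimality and the absence of isolated points are clear. All cylinders of a given length in $\{0,1\}^{\mathbb N}$ are related by bisections of $\mathcal R$, which gives the description of the measures.

It also shows that any two sheet spaces are isomorphic to $U\times[0^k]$ and $U'\times[0^k]$. Here $U,U'$ are sheet spaces over $X$, and $[0^k]$ is a cylinder of some length $k$. Assume that $U'\ne\emptyset$ and $\mu(U)<\mu(U')$ for all $\mu\in M$.

We use [OPR, Proposition 2.1]. In an ordered abelian semigroup, suppose that $x\le my$ for some $m$, and that $f(x)<1$ for all states $f$ with $f(y)=1$. Then $(j+1)x\le jy$ for all large $j$.

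Apply this to sheet spaces over $X$, ordered by embeddability. By minimality, every sheet space embeds in a multiple of $U'$. So the states in question are multiples of invariant measures. It follows that $2^jU$ embeds in $2^jU'$ for large $j$. Since $U\times[0^k]\cong2^jU\times[0^{k+j}]$, and likewise for $U'$, comparison follows. $\square$

**Lemma 4.2.** *Integration over $\beta$ induces an isomorphism*
$$\mathcal H^*(L(\mathcal G)\otimes\mathbb R)\cong\mathcal H^*(L(\mathcal G\times\mathcal R)).$$

*Proof.* Let $\mathcal Q_k$ be the pair groupoid on $\{0,1\}^k$, with the uniform measure. The complex $A(\mathcal G\times\mathcal R)$ is the increasing union of isometric copies of the complexes $A(\mathcal G\times\mathcal Q_k)$. On the $k$-th of these, integration is the map
$$\pi\colon A(\mathcal G\times\mathcal Q_k)\to2^{-k}A(\mathcal G)$$
given by $2^{-k}$ times push-forward along the projection. It does not increase seminorms.

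A base point in $\{0,1\}^k$ gives an isometric section $j$ of $\pi$. The functor underlying $j\pi$ is naturally isomorphic to the identity. The resulting prism homotopy has norm at most $n+1$ in degree $n$, independently of $k$.

Therefore $A(\mathcal G\times\mathcal R)\to A(\mathcal G)\otimes\mathbb Z[1/2]$ induces quasi-isomorphisms on bounded families. Normalization and truncation preserve this property. So $L(\mathcal G\times\mathcal R)\to L(\mathcal G)\otimes\mathbb Z[1/2]$ is a uniform equivalence.

Finally, $L(\mathcal G)\otimes\mathbb Z[1/2]$ is dense in $L(\mathcal G)\otimes\mathbb R$. Proposition 2.3 completes the proof. $\square$

*Proof of Theorem 1.6.* Put $L=L(\mathcal G)\otimes\mathbb R$. Theorem 1.4 and the two lemmas give $H_b^*(G)\cong\mathcal H^*(L)$.

By Hahn–Banach, $H^n(L^*)=H_b^n(\mathcal G)$ for $n\ge2$. Under these identifications $\iota$ is the transfer. It is injective by Proposition 2.4(1), and it does not increase seminorms.

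Fact (F3) now shows that $H^1(L^*)=0$ and that $H^2(L^*)$ is Hausdorff. Statements (1) and (2) follow from Proposition 2.4(1) and (2). Statement (3) follows from Proposition 2.4(3). $\square$

### 4.3 The Entropy Class

Let $\ell^1_0$ be the space of finitely supported real sequences, with the $\ell^1$-norm and basis $e_1,e_2,\dots$. We write $\ell^1_0[2]$ for this space placed in degree $2$. Define
$$h(x)=-\sum_kx_k\log|x_k|,\qquad 0\log0=0.$$
Ribe [Rib] and Kalton [Kal] used this function to show that an extension of $\ell^1$ by a line need not be locally convex. The next lemma is their observation in our language.

**Lemma 4.3.** *The coboundary $\delta h$ defines a non-zero class $\eta\in\mathcal H^3(\ell^1_0[2])$.*

*Proof.* The $2$-simplices of $K(\ell_0^1[2])$ are vectors. The $3$-simplices are quadruples with $x_0+x_2=x_1+x_3$.

The function
$$(s,t)\mapsto(s+t)\log|s+t|-s\log|s|-t\log|t|$$
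is continuous and homogeneous of degree one. Hence $|h(x+y)-h(x)-h(y)|\le C(\|x\|+\|y\|)$ for some constant $C$, and $\delta h$ is locally bounded.

Suppose $\delta h=\delta b$ with $b$ locally bounded and $b(0)=0$. Then $h-b$ is additive, hence $\mathbb Q$-linear. Evaluating at $x_N=(e_1+\dots+e_N)/N$ gives
$$\log N-b(x_N)=-\frac1N\sum_{k\le N}b(e_k).$$
This is impossible for large $N$, since $b$ is bounded on the unit ball. $\square$

*Proof of Theorem 1.7.* Let $\mathcal G=F_2\ltimes X$, let $\mu$ be an invariant measure, and put $L=L(\mathcal G)\otimes\mathbb R$.

We use a vector-valued form of Rolli's quasimorphisms [Rol]. Put $e_{-k}=-e_k$ and $e_0=0$. For an element of $F_2=\langle a,b\rangle$ in reduced syllable form, set
$$q(a^{k_1}b^{l_1}\cdots a^{k_r}b^{l_r})=\sum_ie_{k_i}.$$
In a product, inverse syllables cancel and then at most one pair of syllables merges. So the cocycle $c(v,w)=q(v)+q(w)-q(vw)$ has norm at most $3$. Integrating $c$ against $\mu$ defines a bounded chain map $p\colon L\to\ell^1_0[2]$. It extends to a map $\hat p\colon\hat L\to\ell^1[2]$ of completions.

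Write $[g]$ and $[v|w]$ for the indicator functions of all arrows, respectively all composable pairs, with the given labels. The element
$$\kappa(g)=\sum_{j\ge0}2^{-j-1}[g^{2^j}|g^{2^j}]\in\hat L_2$$
has norm at most $1$ and boundary $[g]$. Moreover, $\hat p(\kappa(g))=q(g)-\bar q(g)$, where $\bar q(g)=\lim_n q(g^n)/n$. Thus
$$z_k=\kappa(a^k)+\kappa(b)-\kappa(a^kb)-[a^k|b]$$
is a cycle of norm at most $4$, and
$$\hat p(z_k)=\bar q(a^kb)-\bar q(a^k)-\bar q(b)=e_k.$$

The assignment $e_k\mapsto z_k$ is therefore a bounded chain map $i\colon\ell^1_0[2]\to\hat L$. The composite $\hat p\,i$ is the inclusion $\ell^1_0[2]\to\ell^1[2]$.

By Proposition 2.3, completion does not change $\mathcal H^*$. With these identifications, $i^*p^*\eta=\eta\neq0$. On the other hand, $i^*$ kills every class in $\iota(H^3(L^*))$, because $\ell_0^1[2]$ is zero in degree $3$.

So $p^*\eta\in\mathcal H^3(L)\cong H_b^3(G)$ is not a transfer class. Products of classes of degree at least $2$ do not contribute to degree $3$, and the theorem follows. $\square$

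Explicitly, let $c_\mu\colon G^2\to\ell^1_0$ be the transfer of $c$. The class just constructed is represented by $\delta(h\circ c_\mu)$.

## 5 Conclusion, Outlook and Further Questions

The proof of Theorem 1.4 separates two tasks. Comparison shows that the size of the unit space is invisible to bounded cohomology. Group completion, applied to all powers at once, then replaces the full group by an abelian object. Of the topology of the action, only the chain complex and its seminorm remain.

For a general admissible groupoid, the theorem reduces the computation to the *integral* complex $L(\mathcal G)$. Our criterion in terms of $H_b^*(\mathcal G)$ needed the factor $\mathcal R$ in order to pass to real coefficients. We have not been able to remove this factor.

**Question 5.1.** Is $\mathcal H^*(L(\mathcal G)\otimes\mathbb R)\to\mathcal H^*(L(\mathcal G))$ an isomorphism for every admissible Hausdorff groupoid?

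This resembles the problem of comparing simplicial volume with its integral foliated version.

The transfer was first studied for transformation groups of manifolds, and the formula suggests what to expect there.

**Question 5.2.** Let $N$ be a closed manifold of large dimension whose fundamental group $\Gamma$ has trivial centre. Is the bounded cohomology of the identity component of its group of volume-preserving homeomorphisms isomorphic to $\mathcal H^*(L(\Gamma)\otimes\mathbb R)$?
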